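\documentclass{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[Boundedness does not give uniqueness]
{Boundedness does not give uniqueness for the cubic Schr\"odinger
equation in three and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
The cubic Schr\"odinger equation in $\RR^d$, $d\ge3$, focusing or
defocusing, has a nonzero $C^\infty$ solution which is uniformly small,
tends to zero at spatial infinity, and vanishes for $t\le0$. Every
Schwartz datum has infinitely many global smooth bounded solutions.
In the proof an external force is replaced by three fast beams.
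Multiplying the beams by inner functions does not change their action
where they cross, but makes them arbitrarily weak far away.
\end{abstract}

\maketitle

\section{Bounded solutions. The Cauchy problem in the Schwartz class}

The free Schr\"odinger equation, like the heat equation, has nonzero
smooth solutions with zero initial data, and the requirement of
boundedness excludes them. Chapouto, Killip and Vi\c san \cite{CKV}
proved that boundedness alone also gives uniqueness for the
Korteweg--de Vries equation. We consider the same problem for
\begin{equation}\label{nls}
i\partial_tu+\Delta u=\mu|u|^2u,\qquad x\in\RR^d,\quad\mu=\pm1,
\end{equation}
and show that for $d\ge3$ the answer is negative. Uniqueness fails even
for solutions which are infinitely smooth, uniformly small and vanish
at infinity (Theorem \ref{main} and Corollary \ref{cor}).

Uniqueness without auxiliary conditions has been studied for
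\eqref{nls} since Kato \cite{Ka}, mostly in Sobolev spaces. In $\RR^3$
it is now known at the critical regularity $\dot H^{1/2}$ \cite{LZ}.
On the line, Kotani, Wang, Xu and Zhang \cite[Lemma 38]{KWXZ} proved it
without decay, for classical solutions with $u$ and $u_x$ bounded.
In the opposite direction, Christ \cite{Ch} constructed nonzero
generalized solutions on the circle with zero data, see also \cite{P}.
These solutions are so rough that the cubic term needs a special
definition. Smooth examples are known for KdV \cite{CK}, but only in a
narrow region around the initial line. We know of no published answer
for bounded solutions of \eqref{nls} with $d\ge3$.

Several ingredients of our proof are borrowed. The plan of removing an
external force step by step, by means of ever higher frequencies, is
that of Shnirelman \cite{Sh} and Christ \cite{Ch}. We use a resonant
rectangle of frequencies as in \cite{CKSTT}, and multiphase geometric
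optics as in \cite{CDS}. Convex combinations of forces are produced by
fast switching, a standard device of control theory; for relaxation and
oscillating controls for \eqref{nls} see \cite{Sa,X}. The new point is
Lemma \ref{screen}. The waves replacing a force of size $\delta^3$ have
size $\delta$, so a direct iteration makes the force grow. That lemma
creates the same waves by an arbitrarily small force.

Let us fix the notation. Put
$$
P=i\partial_t+\Delta,\qquad N(u)=|u|^2u,\qquad F[u]=Pu-\mu N(u).
$$
A \emph{bounded solution} is a bounded continuous function satisfying
\eqref{nls} in the sense of distributions. A \emph{path} is an element
$u$ of $C^\infty([0,T];\cS(\RR^d))$, and $F[u]$ is its \emph{force}.
We write $C_0$ for the continuous functions vanishing at infinity and
$C^m_b$ for the functions with bounded continuous derivatives up to
order $m$. The index $m$ is always an integer greater than $d/2$.
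Fourier transforms are normalized by
$g(x)=\int e^{i\xi\cdot x}\hat g(\xi)\,d\xi$.

We use the following standard facts, see \cite{Ca}.

\begin{theorem}\label{std}
{\rm(a)} In any dimension, let $c(t)$, $V_1(t,x)$, $V_2(t,x)$ be smooth
with all derivatives bounded, and let $f$ be a path. The problem
$$
Pu=cN(u)+V_1u+V_2\bar u+f,\qquad u(0)\in\cS,
$$
has a unique local solution continuous in $H^m$. It extends as long as
it is bounded, and always if $c=0$. If it exists on $[0,T]$, then it is
a path, and it depends smoothly on parameters on which the data depend
smoothly.

{\rm(b)} Let $d\ge3$. If $\|u(0)\|_{H^m}$ is small enough, then
\eqref{nls} has a global solution with
$\|u(t)\|_{H^m}\le C\|u(0)\|_{H^m}$, and higher Sobolev regularity of
the datum persists.
\end{theorem}

Part (a) comes from the inequality
$\|N(u)\|_{H^k}\le C_k\|u\|_\infty^2\|u\|_{H^k}$ and the relation
$[P,x_j]=2\partial_j$. Part (b) comes from the same inequality and the
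endpoint Strichartz estimate \cite{KT}, which controls $u$ in
$L^2_tW_x^{m,2d/(d-2)}\subset L^2_tL^\infty_x$.

From now on $d\ge3$.

\section{Uniqueness and Remote Forces}

We first show what a counterexample cannot look like. The second part
of the next statement extends the argument of \cite[Lemma 38]{KWXZ} to
higher dimensions.

\begin{theorem}\label{uniq}
Two bounded solutions $u,v$ on $[0,T]\times\RR^d$ with $u(0)=v(0)$
coincide in each of the following cases:

{\rm(a)} $u,v\in L^3_tL^6_x$;

{\rm(b)} the spatial derivatives of $u-v$ up to some order $m>d/2$ are
bounded.
\end{theorem}

\begin{proof}
Let $w=u-v$, so that $|Pw|\le C|w|$. In case (a) we have
$Pw\in L^1_tL^2_x$. The free equation has at most one bounded solution
with given data and right hand side, as the Fourier transform shows,
and $w$ is given by Duhamel's formula. Hence $w\in C_tL^2_x$, and
Gronwall's inequality gives $w=0$.

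In case (b) let $\rho=\exp(-\sqrt{1+|x|^2}/L)$ with $L\ge1$, and
$E=\int\rho|w|^2dx$. Since $\|\rho^{1/2}w\|_{H^m}\le CL^{d/2}$,
interpolation and Young's inequality give
\begin{align*}
E'&\le CE+CL^{-1}E^{1/2}\|\nabla(\rho^{1/2}w)\|_2\\
&\le CE+CL^{\frac d{2m}-1}E^{1-\frac1{2m}}\le CE+CL^{d-2m}.
\end{align*}
Thus $E\le CL^{d-2m}$, and we let $L\to\infty$.
\end{proof}

So a second solution has to be fed from infinity by slowly decaying
waves of unbounded frequency. We shall obtain it as a limit of paths
whose forces are small and remote, in the following sense.

Given orthonormal coordinates $x=(x_1,x')$, let $\mathcal F_1$ be the
Fourier transform in $x_1$, and put
\begin{equation}\label{norm}
\|g\|_{*,R}=\int_\RR\ \sup_{x':\,|x_3|\ge R}
|\mathcal F_1g(\xi,x')|\,d\xi,\qquad \|g\|_*=\|g\|_{*,0}.
\end{equation}
Then $\|g\|_\infty\le\|g\|_*\le C\|g\|_{H^m}$. These seminorms do not
change when $g$ is multiplied by a plane wave. They do not increase
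when $g$ is multiplied by a function of $x'$ bounded by one.

Fix an open interval $I$ whose closure lies in $(0,T)$. Let $\delta>0$,
and let $R\ge1$ or $R=-2$. We call a path $u$
\emph{$(R,\delta)$--admissible} if, in some orthonormal coordinates
centered at the origin, and for some compact interval $I_0\subset I$,
\begin{equation}\label{adm}
\begin{gathered}
\operatorname{supp}F[u]\subset I_0\times\{|x_3|\ge R+2\},\\
\|F[u](t)\|_*\le\delta^3,\qquad \|u(t)\|_{*,R}\le\delta/6,
\qquad 0\le t\le T.
\end{gathered}
\end{equation}
The value $R=-2$ means that there is no restriction on the spatial
support. Every path whose force vanishes outside a compact part of $I$
is $(-2,\delta)$--admissible for large $\delta$.

\section{The result}

We begin with the algebra behind the construction. Write
$x=(x_1,x_2,z)$, where $z=(x_3,\dots,x_d)$. For
$\kappa=(\kappa^1,\kappa^2)\in\ZZ^2$ and small $\eps>0$ put
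$$
\phi_\kappa=\eps^{-1}(\kappa^1x_1+\kappa^2x_2)
-\eps^{-2}(\kappa^1+\kappa^2)t.
$$
We use three wave vectors $\kappa_j$, the numbers
$\omega_j=|\kappa_j|^2$, and transversal coordinates $y_j$:
\begin{equation*}
\begin{aligned}
\kappa_1&=(1,0),&\omega_1&=1,&y_1&=x_2,\\
\kappa_2&=(1,1),&\omega_2&=2,&y_2&=(x_1-x_2)/\sqrt2,\\
\kappa_3&=(0,1),&\omega_3&=1,&y_3&=x_1.
\end{aligned}
\end{equation*}
Let $\phi_j=\phi_{\kappa_j}$. A triple $a=(a_1,a_2,a_3)$ of functions on
$\RR^{d-1}$ is considered on $\RR^d$ by means of $a_j=a_j(y_j,z)$.
The nonoscillating part of $N(v+\sum a_je^{i\phi_j})$ is
\begin{equation}\label{zero}
N(v)+2V_av+2g_a,\qquad\text{where}\quad
V_a=\sum|a_j|^2,\quad g_a=a_1\bar a_2a_3 .
\end{equation}
Thus three beams act on a slow wave as a potential and a force.
If $|\Theta(x_3)|=1$, then neither $V_a$ nor $g_a$ changes under the
substitution
\begin{equation}\label{gauge}
(a_1,a_2,a_3)\mapsto(\Theta a_1,\Theta^2a_2,\Theta a_3).
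\end{equation}
The diffraction of the beams does change. Here we need a variable
transversal to all three beams, and for this reason our argument says
nothing about $d=1,2$.

\begin{theorem}\label{main}
Let $d\ge3$, $\mu=\pm1$, $T>0$, $\eta>0$, $m>d/2$, and let
$\varphi_0,\varphi_1\in\cS(\RR^d)$. Then \eqref{nls} has a solution
$$
u\in C^\infty([0,T]\times\RR^d)\cap C([0,T];C_0(\RR^d))
$$
such that
$$
u(0)=\varphi_0,\qquad\|u(T)-\varphi_1\|_{H^m}\le\eta.
$$
Near $t=0$ it coincides with the Schwartz solution, and near $t=T$ it is
continuous in every $H^k$. If $\varphi_0=0$ and
$\varphi_1=\gamma\varphi$ with $\varphi$ and $T$ fixed, then one can have
$\|u\|_\infty=O(|\gamma|^{1/3})$ as $\gamma\to0$, uniformly in $\eta$.
\end{theorem}

Let us take $\varphi_1$ small in $H^m$ and continue $u$ beyond $T$ by
Theorem \ref{std}(b). Distinct $\varphi_1$ give distinct solutions when
the corresponding $\eta$ are small. We get

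\begin{corollary}\label{cor}
Let $d\ge3$ and $\mu=\pm1$.

{\rm(a)} For every $\eta>0$ equation \eqref{nls} has a solution
$u\in C^\infty(\RR\times\RR^d)\cap C(\RR;C_0)$ with $|u|\le\eta$,
which vanishes for $t\le0$ but not identically.

{\rm(b)} Every Schwartz function is the initial value of infinitely many
bounded $C^\infty$ solutions on $[0,\infty)\times\RR^d$.
\end{corollary}

Part (b) includes the data for which the usual solution of the focusing
equation blows up \cite{G}. Note also that the solution in
Theorem \ref{main} has finite mass and energy at both ends of the time
interval, and that these quantities need not be conserved.

The theorem follows by iterating Lemma \ref{step}, which in turn rests
on three lemmas. In all of them $u$ is a given $(R,\delta)$--admissible
path, and we use the coordinates and the interval $I_0$ from
\eqref{adm}. The first lemma brings the force to the form \eqref{zero}.

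\begin{lemma}\label{relax}
For every $m$ and $\eta>0$ there are smooth functions $a_j(t,y,z)$,
bounded by $\delta$ and compactly supported in
$\{t\in I_0,\ |x_3|>R\}$, and a path $v$ such that
\begin{equation}\label{slow}
Pv=\mu\bigl(N(v)+2V_av+2g_a\bigr),\qquad v(0)=u(0),
\end{equation}
and $\|v(t)-u(t)\|_{H^m}\le\eta$ on $[0,T]$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of triples of functions from
$C_c^\infty(\RR^{d-1})$, bounded by $\delta$ and supported in
$\{|x_3|>R\}$. Let $\mathcal P$ be the closed convex hull in
$H^m\times C^m_b$ of the pairs $(g_a,V_a)$, $a\in\mathcal A$.

Let $k_h\ge0$ be a mollifier on $\RR^d$ supported in $|x|\le h<1/2$.
We claim that
\begin{equation}\label{moll}
(k_h*g_a,\ k_h*V_a)\in\mathcal P
\end{equation}
for every Borel triple $a$ bounded by $\delta$ and compactly supported
in $\{|x_3|\ge R+1\}$. For a smooth triple supported in
$\{|x_3|\ge R+1/2\}$ the pair in \eqref{moll} is an average over
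translates of $a$, and these belong to $\mathcal A$. This pair depends
continuously on
$$
(g_a,|a_1|^2,|a_2|^2,|a_3|^2)\in L^2(\RR^d)\times L^1(\RR^{d-1})^3.
$$
So the claim follows by mollifying the $a_j$.

Take a smooth $\rho(x_3)$ with values in $[0,1]$, equal to $0$ for
$|x_3|\le R+1$ and to $1$ for $|x_3|\ge R+2$. If $R=-2$, this means
$\rho=1$. Fix $t$, and put
$$
g=\frac{F[u]}{2\mu}-3\delta^2\rho u .
$$
By \eqref{adm}, there is a probability density $p$ such that
$|\mathcal F_1g(\xi,x')|\le\delta^3\rho(x_3)p(\xi)$.
Every point $re^{i\theta}$ of the closed unit disk is the mean of the
two points $e^{i(\theta\pm\arccos r)}$. Hence
$$
g=\delta^3\rho\int e^{i\xi x_1}\,
\frac{\alpha^+(\xi,x_2,z)+\alpha^-(\xi,x_2,z)}2\,p(\xi)\,d\xi
$$
with Borel functions $\alpha^\pm$ of modulus one.

Let $\chi\in C_c^\infty(\RR^{d-1})$ take values in $[0,1]$ and equal $1$
near the origin, and let $\chi_L=\chi(\cdot/L)$, $L\ge1$. For
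$\tau_0,\dots,\tau_3\in(0,1)$ let $\mathbf 1_j(y,z)$ be the indicator of
the set $\{\rho>\tau_0,\ \chi_L>\tau_j\}$. We apply \eqref{moll} to
$$
a_1=\delta\,\mathbf 1_1\alpha^\pm(\xi,y,z),\qquad
a_2=\delta\,\mathbf 1_2,\qquad a_3=\delta\,\mathbf 1_3e^{i\xi y}.
$$
Then we average over the sign, over $\xi$ with density $p$, and over
the $\tau_j$ with Lebesgue measure. The average may be taken in the
separable space $L^2\times(L^1)^3$, before the convolution. Letting
$h\to0$, we find that $\mathcal P$ contains the pair
$$
g_L=g\prod_j\chi_L(y_j,z),\qquad V_L=\delta^2\rho\sum_j\chi_L(y_j,z).
$$

The functions $V_L$ are bounded in $C^m_b$ uniformly in $L$, and $g_L$
is continuous in $t$ with values in $H^m$. Also
$g_L+V_Lu\to F[u]/2\mu$ in $H^m$ as $L\to\infty$, uniformly in $t$.
So for every $\eta_1>0$ there is a step function
$(g^\circ(t),V^\circ(t))$ with the following properties. It vanishes
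outside $I_0$, its values on $I_0$ are finite convex combinations of
pairs $(g_a,V_a)$ with $a\in\mathcal A$, and
$$
\|V^\circ\|_{C^m_b}\le C,\qquad
\|g^\circ+V^\circ u-F[u]/2\mu\|_{H^m}\le\eta_1 .
$$
Here $C$ does not depend on $\eta_1$. Let $v^\circ$ solve \eqref{slow}
with $(g^\circ,V^\circ)$ in place of $(g_a,V_a)$. By Gronwall's
inequality we can fix $\eta_1$ so that $v^\circ$ exists on $[0,T]$ and
stays within $\eta/2$ of $u$ in $H^m$.

Consider a step on which
$(g^\circ,V^\circ)=\sum_l\theta_l(g_{a^l},V_{a^l})$. Divide it into $n$
equal intervals, and each of them into pieces in the proportions
$\theta_l$. On the $l$-th piece let $a(t)$ be $a^l$ times a smooth
function of $t$ with values in $[0,1]$, which is supported inside the
piece and equals $1$ on all but a fraction $1/n$ of it. Outside $I_0$
let $a=0$. The finitely many functions
$e^{-it\Delta}(g_{a^l}+V_{a^l}v^\circ(t))$ are uniformly continuous in
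$H^m$. Therefore
$$
\sup_t\Bigl\|\int_0^te^{-it'\Delta}
\bigl[g_a-g^\circ+(V_a-V^\circ)v^\circ\bigr](t')\,dt'\Bigr\|_{H^m}\to0,
\qquad n\to\infty .
$$
The norms $\|V_{a(t)}\|_{C^m_b}$ are bounded independently of $n$. By
Duhamel's formula and Gronwall's inequality, for large $n$ the solution
$v$ of \eqref{slow} exists on $[0,T]$ and stays within $\eta/2$ of
$v^\circ$. It is a path by Theorem \ref{std}(a).
\end{proof}

Fix these $a_j$ and $v$. Choose $s_1>0$ so small that
\begin{equation}\label{s1}
I_0+[-s_1,s_1]\subset I,\qquad
|e^{i\tau\Delta_{y,z}}a_j|\le2\delta\quad\text{for }|\tau|\le s_1.
\end{equation}
The amplitudes of the beams will vary along the beams through the slow
variable
$$
s=\eps\ell,\qquad \ell=(x_1+x_2)/2 .
$$
By a \emph{profile} we mean a smooth function $\psi(t,s,y,z)$ with
values in $\cS(\RR^{d-1}_{y,z})$ such that
\begin{equation}\label{flat}
\begin{gathered}
\psi=0\quad\text{where }\dist(t,I_0)>|s|,\\
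\psi\text{ vanishes to infinite order on }\{s=0,\ |x_3|<R\},
\end{gathered}
\end{equation}
and $\psi=0$ for $|s|\ge s_1$. We put
$$
L_j=i(\partial_t+\omega_j\partial_s)+\Delta_{y,z},\qquad
[\psi]_r=\int_\RR\ \sup_{t,\ z,\ r\le|s|\le s_1}
|\mathcal F_y\psi(t,s,\xi,z)|\,d\xi .
$$
The seminorm $[\,\cdot\,]_r$ is submultiplicative and invariant under
complex conjugation. Now we use the freedom \eqref{gauge}.

\begin{lemma}\label{screen}
For every $\eta>0$ there are $s_0\in(0,s_1/6)$, a smooth function
$\Theta(x_3)$ of modulus one, and profiles $\psi_1,\psi_2,\psi_3$ such
that
$$
\psi_j|_{s=0}=\Theta^{\omega_j}a_j,\qquad|\psi_j|\le9\delta,\qquad
[\psi_j]_{s_0}\le\eta .
$$
Moreover, $\Phi_j:=L_j\psi_j-\mu N(\psi_j)$ vanishes for $|s|\le2s_0$,
and $[\Phi_j]_0\le\eta$.
\end{lemma}

\begin{proof}
We take the inner function
$$
\Theta(x_3)=\prod_{l=1}^kb(e^{i\nu_lx_3}),\qquad
b(\zeta)=\frac{\zeta-1/2}{1-\zeta/2},
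$$
with rapidly increasing $\nu_l>0$. We have
$$
b=-\frac12+\frac32\sum_{n\ge1}2^{-n}\zeta^n,\qquad
b^2=\frac14+\sum_{n\ge1}\frac{9n-15}4\,2^{-n}\zeta^n .
$$
So for $\omega=1,2$ the Taylor coefficients $c_n$ of $b^\omega$ satisfy
\begin{equation}\label{coef}
\sum|c_n|\le4,\qquad\max|c_n|=3/4 .
\end{equation}
In the variables $\tau=s/\omega_j$, $\sigma=t-\tau$ the operator $L_j$
becomes $i\partial_\tau+\Delta$, where $\Delta=\Delta_{y,z}$ and
$\sigma$ is a parameter.

Let us examine the effect of one factor. For
$A(\sigma,y,z)\in C_c^\infty$ put
$$
p(A,\tau)=\sup_{\sigma,y,z}|e^{i\tau\Delta}A|,\qquad
q(A,r)=\int\sup_{\sigma,\ z,\ r\le|\tau|\le s_1}
|\mathcal F_ye^{i\tau\Delta}A|\,d\xi ,
$$
and $A_\nu=b(e^{i\nu x_3})^\omega A$. By Galilean invariance,
$$
e^{i\tau\Delta}A_\nu=\sum_nc_ne^{i(n\nu x_3-n^2\nu^2\tau)}
(e^{i\tau\Delta}A)(\sigma,y,x_3-2n\nu\tau,x_4,\dots).
$$
In particular, $p(A_\nu,\tau)\le4p(A,\tau)$ for all $\tau$. If
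$|\tau|\ge r>0$, then at each point at most one $n$ satisfies
$|x_3-2n\nu\tau|<\nu r$. The functions $e^{i\tau\Delta}A$ with
$|\tau|\le s_1$ form a bounded set in $\cS$. So the remaining terms are
negligible as $\nu\to\infty$, and \eqref{coef} gives
\begin{equation}\label{gain}
\begin{aligned}
p(A_\nu,\tau)&\le\tfrac34p(A,\tau)+o(1)
\quad\text{uniformly for }r\le|\tau|\le s_1,\\
q(A_\nu,r)&\le\tfrac34q(A,r)+o(1).
\end{aligned}
\end{equation}

The factors $4$ do not accumulate. Indeed, suppose that
\begin{equation}\label{keep}
|A|\le\delta,\qquad p(A,\tau)\le8\delta\quad\text{for }|\tau|\le s_1 .
\end{equation}
By continuity there is $r>0$ such that $p(A,\tau)\le2\delta$ for
$|\tau|\le r$. For these $\tau$ we have $p(A_\nu,\tau)\le8\delta$. For
$r\le|\tau|\le s_1$ we have $p(A_\nu,\tau)\le6\delta+o(1)$. Since
$|A_\nu|=|A|$, the function $A_\nu$ satisfies \eqref{keep} for all
large $\nu$. The functions $a_j$ satisfy \eqref{keep} by \eqref{s1}.

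Now let $0<\eta_1<\min(\delta,1)$. We choose the parameters in the
following order. First take $k$ such that $(3/4)^kq(a_j,0)\le\eta_1/2$
for $j=1,2,3$. Put $A_j=\Theta^{\omega_j}a_j$. Whatever the $\nu_l$ are,
the Fourier transforms in $(y,z)$ satisfy
$$
\int\sup_\sigma|\hat A_j|\le
M:=4^k\max_j\int\sup_\sigma|\hat a_j| .
$$
Next take $s_0\in(0,s_1/6)$ such that $72s_0M^2\le1$ and
$24s_0M^3\le\eta_1$. Finally choose $\nu_1,\dots,\nu_k$ one after
another. By \eqref{gain} and the previous paragraph, they can be taken
so large that the three functions $A_j$ satisfy \eqref{keep} and
$q(A_j,s_0/2)\le\eta_1$.

Let $\chi_0(s)$ be a smooth function with values in $[0,1]$, equal to
$1$ for $|s|\le2s_0$ and to $0$ for $|s|\ge3s_0$. We solve
\begin{equation}\label{prof}
i\partial_\tau w_j+\Delta w_j=\mu\chi_0(\omega_j\tau)N(w_j),\qquad
w_j|_{\tau=0}=A_j,
\end{equation}
in the Banach algebra of functions $w$ with
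$\hat w\in L^1\bigl(\RR^{d-1};C(I_0\times[-s_1,s_1])\bigr)$.
The Duhamel integral with the factor $\chi_0$ has norm at most $3s_0$
there. So the usual map is a contraction on the ball of radius $2M$,
and $w_j-e^{i\tau\Delta}A_j$ has norm at most $3s_0(2M)^3\le\eta_1$.
For $\sigma\notin I_0$ we put $w_j=0$. Being bounded, $w_j$ is smooth
with values in $\cS$ by Theorem \ref{std}(a). In the variables $(t,s)$,
with $|s|\le s_1$, we obtain
$$
|w_j|\le9\delta,\qquad[w_j]_{s_0}\le2\eta_1 .
$$
The first condition in \eqref{flat} holds for $w_j$ because
$|t-\sigma|\le|s|$. The second one holds because $A_j=0$ for $|x_3|<R$,
and \eqref{prof} expresses all $\tau$--derivatives at $\tau=0$ through
derivatives of $A_j$.

Let $\chi_1(s)$ be a similar cutoff, depending only on $s_1$, equal to
$1$ for $|s|\le s_1/2$ and supported in $|s|<s_1$. Put
$\psi_j=\chi_1w_j$. Then
$$
\Phi_j=i\omega_j\chi_1'w_j+\mu(\chi_0\chi_1-\chi_1^3)N(w_j).
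$$
This vanishes for $|s|\le2s_0$, and
$[\Phi_j]_0\le4\|\chi_1'\|_\infty\eta_1+8\eta_1^3$. It remains to take
$\eta_1$ small.
\end{proof}

Our first approximation to the new path is
$$
U_0=v+\sum_j\psi_j(t,\eps\ell,y_j,z)e^{i\phi_j}.
$$
To correct it we introduce three kinds of terms. Fix a smooth function
$h_+(\ell)$ equal to $0$ for $\ell\le-1$ and to $1$ for $\ell\ge1$, and
put $h_-=1-h_+$.

A \emph{beam term} is $h_\pm(\ell)\psi(t,\eps\ell,y_j,z)e^{i\phi_j}$,
where $\psi$ is a profile.

A \emph{local term} is $c(t,\eps\ell,x)e^{i\phi_\kappa}$ with
$\kappa\in\ZZ^2$. Here $c(t,s,x)$ and all its derivatives are Schwartz
functions of $x$, uniformly in $(t,s)\in[0,T]\times\RR$. If
$\kappa\ne0$, we also require that $c$ satisfy \eqref{flat}.

A \emph{core term} is a local term in which $c$ does not depend on $s$.
For $\kappa\ne0$ it is supported in $I_0\times\{|x_3|\ge R\}$.

The functions $\psi$ and $c$ do not depend on $\eps$. We denote by
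$\cE_J$ the set of finite sums of local and beam terms multiplied by
powers $\eps^n$, $n\ge J$.

\begin{lemma}\label{wkb}
For every $J\ge1$ there is $U=U_0+U_1$ such that
\begin{equation}\label{res}
F[U]=\sum_j\Phi_j(t,\eps\ell,y_j,z)e^{i\phi_j}+D+E,\qquad E\in\cE_J.
\end{equation}
Here $U_1\in\cE_1$ consists of core and beam terms and vanishes at
$t=0$, and $D\in\cE_1$ consists of beam terms whose profiles vanish for
$|s|\le2s_0$.
\end{lemma}

\begin{proof}
We start with the rules of computation. By Taylor's formula,
\begin{equation}\label{taylor}
c(t,\eps\ell,x)=c(t,0,x)+\eps\tilde c(t,\eps\ell,x),\qquad
\tilde c(t,s,x)=\ell\int_0^1(\partial_sc)(t,\theta s,x)\,d\theta ,
\end{equation}
and $\tilde c$ inherits \eqref{flat} from $c$. So a local term equals a
core term modulo $\cE_1$.

Consider a product $X\bar YZ$ of three terms. It is local if one of the
factors is local, or if two of them are beam terms with different $j$.
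If it has $\kappa\ne0$, then some factor has $\kappa\ne0$, so
\eqref{flat} holds. Otherwise all three factors are beam terms with the
same $j$. The functions $h_\pm^3-h_\pm$ and $h_+h_-$ have compact
support, and $(\ell,y_j,z)$ are linear coordinates in $\RR^d$. Hence,
modulo a local term, the product is a beam term if the three signs
agree, and is zero if they do not.

For a core term and for a beam term we have, respectively,
\begin{align}
P(ce^{i\phi_\kappa})&=
\bigl(\eps^{-2}\Omega_\kappa c+2i\eps^{-1}\kappa\cdot\nabla c+Pc\bigr)
e^{i\phi_\kappa},\label{Pc}\\
P(h_\pm\psi e^{i\phi_j})&=
\bigl(i\eps^{-1}\omega_jh_\pm'\psi+h_\pm L_j\psi+c_\psi\bigr)e^{i\phi_j}
\quad\text{modulo }\cE_1 .\label{Pb}
\end{align}
Here $c_\psi e^{i\phi_j}$ is a local term, and
$\Omega_\kappa=\kappa^1+\kappa^2-|\kappa|^2$. The number
$\Omega_\kappa$ vanishes only for $\kappa=0,\kappa_1,\kappa_2,\kappa_3$.

For $U=U_0$ we take $D=0$. We have
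$P(\psi_je^{i\phi_j})=(L_j\psi_j)e^{i\phi_j}$ modulo $\cE_1$. So, by the
definition of $\Phi_j$, the error $E$ is a sum of core terms modulo
$\cE_1$. The core term with $\kappa=0$ vanishes by \eqref{zero},
\eqref{gauge} and \eqref{slow}. Now we alternate two corrections,
beginning with the first one for $J=0$.

\emph{First correction.} Let $J\ge0$, and suppose that, modulo
$\cE_{J+1}$, the error is a sum of core terms $\eps^Jce^{i\phi_\kappa}$
with $\kappa\ne0$. If $\Omega_\kappa\ne0$, we add
$-\eps^{J+2}\Omega_\kappa^{-1}ce^{i\phi_\kappa}$ to $U$. If
$\kappa=\kappa_j$, we use the coordinates $(\ell,y_j,z)$, in which
$2\kappa_j\cdot\nabla=\omega_j\partial_\ell$, and write
$$
\frac i{\omega_j}\int_{-\infty}^\ell c\,d\ell'
=h_+(\ell)c_\infty(t,y_j,z)+c_1(t,x).
$$
Here $c_\infty$ is the limit of the left hand side as $\ell\to+\infty$.
The integration does not involve $t$ or $x_3$. So $c_1e^{i\phi_j}$ is a
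core term and $\chi_0(s)c_\infty$ is a profile, where $\chi_0$ is the
cutoff from \eqref{prof}. We add
$\eps^{J+1}(h_+\chi_0c_\infty+c_1)e^{i\phi_j}$ to $U$. In both cases the
given term is cancelled, by \eqref{taylor}--\eqref{Pb}. The
nonlinearity changes by an element of $\cE_{J+1}$. So the new error
belongs to $\cE_{J+1}$.

\emph{Second correction.} Let $J\ge1$ and $E\in\cE_J$. Modulo
$\cE_{J+1}$ and $\eps^J$ times core terms with $\kappa\ne0$,
$$
E=\eps^J\Bigl(c+\sum_{j,\pm}h_\pm\varrho_j^\pm e^{i\phi_j}\Bigr),
$$
where $c$ is a path and the $\varrho^\pm_j$ are profiles. For
$\varrho=\varrho_j^\pm$ let $\vartheta=\vartheta_j^\pm$ solve
$$
L_j\vartheta-\mu\bigl(2|\psi_j|^2\vartheta+\psi_j^2\bar\vartheta\bigr)
=-\varrho,\qquad\vartheta|_{s=0}=0 .
$$
On each line $t-s/\omega_j=\mathrm{const}$ this is a linear problem
covered by Theorem \ref{std}(a). If $\dist(t,I_0)>|s|$, then the same
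inequality holds on the segment of this line joining $(t,s)$ to
$\{s=0\}$, so $\vartheta(t,s)=0$. Differentiating the equation at $s=0$
gives the second condition in \eqref{flat}. Thus $\chi_0\vartheta$ is a
profile. Let also $w$ be the path solving
$$
Pw-\mu\bigl(2(|v|^2+V_a)w+v^2\bar w\bigr)=-c,\qquad w(0)=0 .
$$
We add
$\eps^J\bigl(w+\sum h_\pm\chi_0\vartheta_j^\pm e^{i\phi_j}\bigr)$
to $U$.

The terms of degree two and three in this addition lie in
$\cE_{2J}\subset\cE_{J+1}$. The beam terms of order $\eps^J$ in the new
error have the profiles
$(1-\chi_0)\varrho+i\omega_j\chi_0'\vartheta$. They vanish for
$|s|\le2s_0$, and we move them to $D$. Since $\vartheta|_{s=0}=0$,
formula \eqref{taylor} shows that the first term in \eqref{Pb}
contributes a local term of order $\eps^J$ with $\kappa=\kappa_j$. For
the same reason the local terms of the nonlinearity which contain
$\vartheta$ lie in $\cE_{J+1}$. Finally, at $s=0$ the nonoscillating
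part of $2|U_0|^2w+U_0^2\bar w$ is $2(|v|^2+V_a)w+v^2\bar w$. So the
core term of order $\eps^J$ with $\kappa=0$ is cancelled by the equation
for $w$. We are in the situation of the first correction, and the
induction continues.
\end{proof}

\begin{lemma}\label{step}
Let $u$ be $(R,\delta)$--admissible. For all $m$ and $\eta,\delta'>0$
there are an arbitrarily large $R'$ and an $(R',\delta')$--admissible
path $u'$ such that $u'=u$ for $t\le\inf I$, and
\begin{align}
\|u'(t)-u(t)\|_\infty&\le28\delta, &&0\le t\le T,\label{e1}\\
\|u'(t)-u(t)\|_{H^m(|x|<R)}&\le\eta, &&0\le t\le T,\label{e2}\\
\|u'(t)-u(t)\|_{H^m(\RR^d)}&\le\eta, &&\sup I\le t\le T.\label{e3}
\end{align}
\end{lemma}

\begin{proof}
We apply Lemma \ref{relax} so that $\|v-u\|_{H^m}\le\eta/2$ and
$\|v-u\|_\infty\le\delta/2$. Then we apply Lemma \ref{screen} with the
accuracy $\eta_2=\min(\delta'^3,\delta'/6)/4$, and Lemma \ref{wkb} with
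$J=m+d+1$. Only $\eps$ remains free. Let $u'$ solve
$$
F[u']=f':=\sum_j\Phi_j(t,\eps\ell,y_j,z)e^{i\phi_j}+D,\qquad
u'(0)=u(0).
$$
For each $\eps$ the function $f'$ is a path, and it vanishes for $t$
outside $I_0+[-s_1,s_1]\subset I$. In particular, $u'=u$ for
$t\le\inf I$.

The difference $r=u'-U$ satisfies
$$
Pr=\mu\bigl(N(U+r)-N(U)\bigr)-E,\qquad r(0)=0 .
$$
Put $\|r\|_\eps^2=\sum_{|\alpha|\le m}\|(\eps\partial_x)^\alpha r\|_2^2$.
The functions $(\eps\partial_x)^\alpha U$ are bounded uniformly in
$\eps$. Rescaling the algebra property of $H^m$, we get
$$
\|N(U+r)-N(U)\|_\eps\le
C\bigl(1+\eps^{-d/2}\|r\|_\eps\bigr)^2\|r\|_\eps .
$$
Beam terms are supported in $|\ell|\le s_1/\eps$, so
$\|E\|_\eps\le C\eps^{J-1/2}$. By Gronwall's inequality and continuity,
for small $\eps$ the function $r$ exists on $[0,T]$ and
$\|r\|_\eps\le C\eps^{J-1/2}$. Therefore $u'$ is a path, and
\begin{equation}\label{dec}
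u'=v+\sum_j\psi_je^{i\phi_j}+U_1+r,\qquad\|r\|_{H^m}=O(\eps).
\end{equation}

Since $|\psi_j|\le9\delta$ and $U_1=O(\eps)$, we get \eqref{e1} for
small $\eps$. In the ball $|x|<R$ the core terms with $\kappa\ne0$
vanish. In the same ball $s=O(\eps)$, so by \eqref{flat} all derivatives
of the beam terms are $O(\eps^n)$ for every $n$. For $t\ge\sup I$ both
kinds of terms vanish in the whole space. The core terms of $U_1$ with
$\kappa=0$ are $O(\eps)$ in $H^m$. This gives \eqref{e2} and \eqref{e3}.

It remains to check admissibility. We use the new orthonormal
coordinates
$$
\tilde x_1=\frac{x_1-x_2}{\sqrt2},\qquad\tilde x_2=x_3,\qquad
\tilde x_3=\frac{x_1+x_2}{\sqrt2},\qquad\tilde x_n=x_n\quad(n>3),
$$
and from now on the seminorms \eqref{norm} refer to them. The variables
$\ell=\tilde x_3/\sqrt2$ and $z$ do not depend on $\tilde x_1$, and
$y_j=\gamma_j\tilde x_1+\gamma_j'\tilde x_3$ with $\gamma_j\ne0$. Put
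$R'=\sqrt2s_0/\eps$. Then $|\tilde x_3|\ge R'$ means $|s|\ge s_0$.
Fourier inversion in $y$ shows that for every profile $\psi$
$$
\|\psi(t,\eps\ell,y_j,z)e^{i\phi_j}\|_*\le[\psi]_0,\qquad
\|\psi(t,\eps\ell,y_j,z)e^{i\phi_j}\|_{*,R'}\le[\psi]_{s_0}.
$$
In particular $\|D\|_*$ and $\|U_1\|_*$ are $O(\eps)$, and so is
$\|r\|_*$ by \eqref{dec}. Thus
$$
\|f'\|_*\le3\eta_2+O(\eps),\qquad
\|u'\|_{*,R'}\le\|v\|_{*,R'}+3\eta_2+O(\eps).
$$
The path $v$ does not depend on $\eps$, so $\|v\|_{*,R'}\to0$ uniformly
in $t$ as $\eps\to0$. Finally, $f'$ is supported in
$|\tilde x_3|\ge2R'$. Hence $u'$ is $(R',\delta')$--admissible for all
small $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $\varphi_0=\varphi_1=0$, take $u=0$. Otherwise let $v_0$ and $v_1$ be
the local Schwartz solutions of \eqref{nls} with $v_0(0)=\varphi_0$ and
$v_1(T)=\varphi_1$. Take a smooth cutoff $\chi(t)$ equal to $1$ near
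zero and with sufficiently small support, and put
$$
u_0=\chi(t)v_0+\chi(T-t)v_1 .
$$
The force of this path vanishes near $t=0$ and $t=T$. So for a suitable
$I$ the path $u_0$ is $(-2,\delta_0)$--admissible, where
$$
\delta_0=\sup_t\max\bigl(6\|u_0(t)\|_*,\ \|F[u_0](t)\|_*^{1/3}\bigr).
$$
Let $\delta_n=2^{-n}\delta_0$ and $R_0=-2$. Given an
$(R_n,\delta_n)$--admissible path $u_n$, we apply Lemma \ref{step} with
$m+n$, $2^{-n-1}\eta$ and $\delta_{n+1}$ in place of $m$, $\eta$ and
$\delta'$. We get an $(R_{n+1},\delta_{n+1})$--admissible path $u_{n+1}$
with $R_{n+1}\ge n+1$.

By \eqref{e1} the paths $u_n$ converge uniformly to a function
$u\in C([0,T];C_0)$ with $\|u\|_\infty\le57\delta_0$. By \eqref{e2} all
their spatial derivatives converge uniformly on $[0,T]\times B$ for
every ball $B$. On this set $F[u_n]=0$ for large $n$. Hence $u$ solves
\eqref{nls}, and the equation shows that it is smooth in $t$ as well.

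For $t\le\inf I$ we have $u=u_0$. For $t\ge\sup I$ the convergence holds
in every $H^k$, uniformly in $t$, by \eqref{e3}, and
$\|u(T)-\varphi_1\|_{H^m}\le\eta$. Finally, let $\varphi_0=0$ and
$\varphi_1=\gamma\varphi$ with small $\gamma$. Then $\chi$ can be chosen
independently of $\gamma$, and both $u_0$ and $F[u_0]$ are
$O(|\gamma|)$ in $H^m$. So $\delta_0=O(|\gamma|^{1/3})$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{CDS} R. Carles, E. Dumas and C. Sparber,
\emph{Multiphase weakly nonlinear geometric optics for Schr\"odinger
equations}, SIAM J. Math. Anal. \textbf{42} (2010), 489--518.

\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger equations},
Courant Lecture Notes in Mathematics, vol. 10, Amer. Math. Soc., 2003.

\bibitem{CKV} A. Chapouto, R. Killip and M. Vi\c san,
\emph{Bounded solutions of KdV: uniqueness and the loss of almost
periodicity}, arXiv:2209.07501.

\bibitem{Ch} M. Christ, \emph{Nonuniqueness of weak solutions of the
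nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{CK} A. Cohen and T. Kappeler, \emph{Nonuniqueness for solutions
of the Korteweg--de Vries equation}, Trans. Amer. Math. Soc.
\textbf{312} (1989), 819--840.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and
T. Tao, \emph{Transfer of energy to high frequencies in the cubic
defocusing nonlinear Schr\"odinger equation}, Invent. Math.
\textbf{181} (2010), 39--113.

\bibitem{G} R. T. Glassey, \emph{On the blowing up of solutions to the
Cauchy problem for nonlinear Schr\"odinger equations}, J. Math. Phys.
\textbf{18} (1977), 1794--1797.

\bibitem{Ka} T. Kato, \emph{On nonlinear Schr\"odinger equations, II.
$H^s$-solutions and unconditional well-posedness}, J. Anal. Math.
\textbf{67} (1995), 281--306.

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates},
Amer. J. Math. \textbf{120} (1998), 955--980.

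\bibitem{KWXZ} S. Kotani, Y. Wang, J. Xu and S. Zhang,
\emph{Global flows for the cubic nonlinear Schr\"odinger equation
without decay assumptions}, arXiv:2609.23324.

\bibitem{LZ} Y. Luo and J. Zheng, \emph{Unconditional uniqueness for the
cubic nonlinear Schr\"odinger equation in $\dot H^{1/2}(\RR^3)$},
arXiv:2610.06501.

\bibitem{P} Q. Peng, \emph{Sharp non-uniqueness of singular solutions to
the one-dimensional periodic cubic nonlinear Schr\"odinger equation},
arXiv:2608.07866.

\bibitem{Sa} A. Sarychev, \emph{Controllability of the cubic
Schroedinger equation via a low-dimensional source term},
arXiv:1105.1728.

\bibitem{Sh} A. Shnirelman, \emph{On the nonuniqueness of weak solution
of the Euler equation}, Comm. Pure Appl. Math. \textbf{50} (1997),
1261--1286.

\bibitem{X} \emph{Small-time global controllability of NLS on torus with
localized internal control}, preprint, arXiv:2612.33071.

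\end{thebibliography}

\end{document}
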